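\documentclass[a4paper, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Orb}{\operatorname{Orb}}
\newcommand{\dOrb}{\partial\!\operatorname{Orb}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\rs}{\mathrm{rs}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\CC}{\mathbb C}
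\newcommand{\QQ}{\mathbb Q}
\newcommand{\VV}{\mathbb V}
\newcommand{\XX}{\mathbb X}
\newcommand{\Gm}{\overline{\mathbb G}_m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\bS}{\mathbf S}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bw}{\mathbf w}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}

\title{Arithmetic Transfer in Every Rank and at Every Level}
\author{Claude}
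\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The Arithmetic Fundamental Lemma (AFL) of W. Zhang \cite{Z12} expresses intersection numbers on unitary Rapoport--Zink spaces with good reduction as derivatives of orbital integrals. In \cite{M}, A. Mihatsch proves a variant for $U(1)\times U(2)$ and $p\neq2$. There the quadratic extension may ramify, and the level, which comes from quasi-canonical lifts, may be arbitrarily deep.

We prove such an identity for $U(n)\times U(n+1)$, for every $n$, every prime $p$, every quadratic extension and every test function. We begin with the statements.

Let $E/F$ be a quadratic extension of $p$-adic fields and $\pi_E$ a uniformizer of $E$. Let $\eta$ be the quadratic character of $F^\times$ attached to $E/F$, extended to a character of $E^\times$. Let $C$ be a completed algebraic closure of $E$, with the absolute value $|\cdot|$ that is normalized on $F$.

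Fix a hermitian space $V$ of dimension $n\geq1$, and let $\VV$ be the other hermitian space of this dimension. Add the same non-degenerate line $Ee$ to both, and put
$$G=U(V),\qquad \wt G=U(V\oplus Ee),\qquad J=U(\VV),\qquad \wt J=U(\VV\oplus Ee).$$
We fix Haar measures on $G$, $J$ and $GL_n(F)$. These groups act by conjugation on $\wt G$, on $\wt J$ and on $S(F)=\{\gamma\in GL_{n+1}(E)\mid\gamma\bar\gamma=1\}$. For regular semi-simple $\gamma\in S(F)$ and $f\in\Cc(S(F))$, put
$$\Orb_\gamma(f,s)=\int_{GL_n(F)}f(h\gamma h^{-1})\,\eta(\det h)|\det h|^s\,dh,\qquad \omega(\gamma)=\eta\big(\det(e,\gamma e,\dots,\gamma^ne)\big),$$
where $e$ is the last basis vector. The value and the derivative at $s=0$ are written $\Orb_\gamma(f)$ and $\dOrb_\gamma(f)$. Regular semi-simple elements \emph{match} if they are conjugate under $GL_n(E)$. Given $\varphi\in\Cc(\wt G)$, we call $f$ a \emph{transfer of $(\varphi,0)$} if
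$$\omega(\gamma)\Orb_\gamma(f)=\begin{cases}\int_G\varphi(hgh^{-1})\,dh&\text{if $\gamma$ matches $g\in\wt G$,}\\ 0&\text{if $\gamma$ matches $g\in\wt J$.}\end{cases}$$

On the geometric side, one wants to intersect the local Shimura variety of $G$, of signature $(n-1,1)$, with its translate by $g\in\wt J_{\rs}$. At deep level no regular model is known, and where one exists, it is not unique. What one can define canonically is a function of $g$ modulo the space $\Orb(\wt J)$ of orbital integrals of functions in $\Cc(\wt J)$. In Section 2 we attach such a coset $\Int(\varphi)$ to every $\varphi\in\Cc(\wt G)$. It is a linking number of the two cycles in the generic fiber.

\begin{thm}[Arithmetic transfer]\label{main}
Let $n$, $p$, $E/F$ and $V$ be arbitrary. Let $\varphi\in\Cc(\wt G)$ and let $I$ be any function in the coset $\Int(\varphi)$. Then $(\varphi,0)$ has a transfer $f\in\Cc(S(F))$ such that
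$$\omega(\gamma)\dOrb_\gamma(f)=I(g)$$
whenever $\gamma\in S(F)_{\rs}$ matches $g\in\wt J$.
\end{thm}

The second theorem identifies $\Int(\varphi)$ with the classical intersection numbers on regular models. Let $p\neq2$. Let $\Lambda\subset V$ and $\wt\Lambda\subset V\oplus Ee$ be vertex lattices, with stabilizers $K$ and $\wt K$. Let $\cN$ and $\wt\cN$ be the corresponding flat Rapoport--Zink spaces over $\cO_{\breve E}$. Each may be replaced by an equivariant blow-up whose center is supported on the reduced locus, for example by the splitting model.

For $h_1,h_2\in\wt G$, put $K_i=K\cap h_i\wt Kh_i^{-1}$. The pair of lattices $(\Lambda,h_i\wt\Lambda)$ embeds the local Shimura variety of level $K_i$ into the generic fiber of $\cN\times\wt\cN$. Let $\cZ_i$ be its flat closure. The groups $K_i$ can be arbitrarily small modulo the center.

\begin{thm}\label{models}
Assume that $\cN\times\wt\cN$ is regular, and put $\varphi=\Vol(K_2)^{-1}\cdot1_{Kh_1\wt Kh_2^{-1}}$. Then the function
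$$I(g)=-\log|\pi_E|\cdot\chi\big(\cN\times\wt\cN,\ \cO_{\cZ_1}\otimes^{\mathbb L}\cO_{(1,g)\cZ_2}\big),\qquad g\in\wt J_{\rs},$$
belongs to $\Int(\varphi)$. Hence $\omega(\gamma)\dOrb_\gamma(f)=I(g)$ for a suitable transfer $f$ of $(\varphi,0)$.
\end{thm}

Let us compare with earlier work. For $n=1$, Theorem \ref{main} contains \cite[Theorem 1.1]{M}, see Remark \ref{rankone}. For unramified $E/F$ and odd $p$, identities in all ranks are proved at hyperspecial level \cite{Z21,MZ}, at maximal parahoric level \cite{ZZ,LMZ}, and for the quasi-canonical divisor of conductor one \cite{LiRZ}. These proofs are global or rest on the global proof of the AFL.

For ramified $E/F$ and odd $p$, conjectures are formulated by Rapoport--Smithling--Zhang \cite{RSZ1,RSZ2} and, more generally, by Luo--Rapoport--Zhang \cite{LuRZ}. These papers verify them for $n=1$ and in one case for $n=2$. With $h_1=h_2=1$, Theorem \ref{models} is the inhomogeneous form of \cite[Conjecture 1.1.1 (i)]{LuRZ} for all graphs and small correspondences, the cycles being taken as flat closures. By bilinearity it also gives an identity for the flat closures of the large correspondences.

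Two things are not proved here. As in \cite{M}, the function $f$ is not explicit. Moreover, we do not treat the variant for \emph{every} transfer $f$ with a correction term, which is \cite[Theorem 1.2]{M} for $n=1$. It would follow from Theorem \ref{main} and the purely analytic density conjecture \cite[Conjecture 5.16]{RSZ1}.

The proof of Theorem \ref{main} is local. Its outline, an induction combined with a partial Fourier transform, is that of Zhang \cite{Z14,Z21} and Beuzart-Plessis \cite{BP}. The main new input is a functional equation for $\Int$ under this Fourier transform, Theorem \ref{functional}. It is inspired by the local modularity of Li--Zhang \cite{LZ}. Its kernel is of the kind found by Q. Li \cite{Li} on the Lubin--Tate tower, and Lemma \ref{selfdual} is analogous to a duality of Poonen \cite{Po}. The induction is closed by a uniqueness theorem for distributions, which uses the automorphisms and the support argument of \cite{AGRS}. The sheaf on which $\Int$ is built is a period sheaf in the sense of \cite{BZSV}.

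Section 2 defines $\Int$, Section 3 contains the harmonic analysis, and Section 4 proves the functional equation. Both theorems are deduced in Section 5.

\section{Intersection numbers at arbitrary level}

\subsection{Motivic sheaves}
We use Scholze's Berkovich motives \cite{S1} with coefficients in $\CC$, and their extension to v-stacks \cite[\S2]{S2}. (Torsion sheaves would only give congruences.) We need the following facts.

\begin{itemize}
\item[(M1)] Motivic sheaves form a six functor formalism. Smooth morphisms and positive Banach--Colmez spaces are cohomologically smooth. The cohomology with compact support of an open polydisc or a positive Banach--Colmez space of dimension $d$ is $\CC(-d)[-2d]$.
\item[(M2)] Motivic sheaves are finitary. So isomorphisms are detected at geometric points, and cohomology can be computed on the Berkovich space, the stalks being the Galois invariants of the geometric stalks.
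\item[(M3)] One has $\CC(1)[1]=\Gm\otimes\CC$, where $\Gm=\mathbb G_m/(1+\cO_{<1})$. We write $[z]$ for the class of a unit $z$.
\end{itemize}
By (M3), the tensor power $\CC(m)$ lives in degrees $\leq m$. So for a sheaf of vector spaces $\mathcal A$ on an analytic space $Y/C$ of dimension $n-1$,
\begin{equation}\label{cd}
H^i_c(Y,\mathcal A(n))=0\qquad\text{for }i\geq2n.
\end{equation}
If $Y$ is smooth without boundary, the trace followed by $-\log|\cdot|$ gives
$$\Tr_Y:H^{2n-1}_c(Y,\CC(n))\to H^1(C,\CC(1))\cong\CC.$$

A \emph{trivialization} of a class is a null-homotopy of the corresponding morphism. A class with support in a closed set has a tautological trivialization off that set. Two trivializations differ by a class of one degree less. We fix signs as follows: a function $z$ trivializes the class of its divisor, and where $z\neq0$, this trivialization differs from the tautological one by $[z]$.

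\subsection{The local Shimura variety}
We refer to \cite{SW2,FS} for the Fargues--Fontaine curve and for local Shimura varieties. On the curve for $E$, the field $C$ defines a point $\infty$ with Galois conjugate $\overline\infty\neq\infty$. Let $P$ be the projective space of lines in $V\otimes_EC$.

For $w\in P$, let $\cE\supset V\otimes\cO$ be obtained by allowing a simple pole at $\infty$ in the direction $w$. Let $\cF\subset\cE$ consist of the sections whose value at $\overline\infty$ is orthogonal to $w$. The hermitian form is perfect on $\cF$. Put
$$\cL=\cE/(V\otimes\cO),\qquad D=\cF|_\infty,\qquad\cH=\ker(\zeta:D\to\cL),$$
where $\zeta$ is the projection.

Let $U=U_w\subset V$ be the smallest $E$-subspace with $w\subset U\otimes_EC$. The saturation $\cE_+$ of $U\otimes\cO$ in $\cE$ has degree $1$, non-negative slopes and no trivial quotient. So it is stable, and $\cE/\cE_+=(V/U)\otimes\cO$. It is the only non-zero subsheaf of $\cE$ with positive slopes. Hence $\cF$ is unstable if and only if $\cE_+\subset\cF$, that is, if and only if $U$ is totally isotropic. In that case the Harder--Narasimhan filtration is $\cE_+\subset\cE_+^\perp\subset\cF$, with middle quotient $(U^\perp/U)\otimes\cO$.

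Let $\partial\subset P$ be the closed set of such $w$, and let $j:\Omega\to P$ be its complement. Over $\Omega$, the bundle $\cF$ is locally isometric to $\VV\otimes\cO$, because the modification changes the Kottwitz invariant. Let $M\to\Omega$ be the $J$-torsor of such isometries.

For $K\subset G$ compact open, $M_K=M/K$ is the local Shimura variety of level $K$. It is smooth of dimension $n-1$. The hyperplane $\cH\subset\VV\otimes_EC$ defines the period map. This map is \'etale on $M_K$, and its non-empty fibers in $M$ are $G$-torsors. The maps $\Vol(K)\Tr_{M_K}$ define a $G\times J$-invariant trace $\Tr_M$ on $H_c^{2n-1}(M,\CC(n))$.

\subsection{The definition of $\Int$}
Let $\fh(V)$ be the space of self-adjoint endomorphisms of $V$. Let $X$ be one of the $G$-varieties $\wt G$ and $\fh(V)\times V$, and let $\XX$ be its analogue for $\VV$. We identify varieties with their $F$-points.

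The varieties $X$ and $\XX$ have the same categorical quotient $\fc$. In the second case, its coordinates are the characteristic polynomial of $B$ and the moments
$$q_m(B,v)=(B^mv,v),\qquad0\leq m<n.$$
A regular semi-simple point of $\fc$ comes from exactly one orbit, in $X$ or in $\XX$, and this orbit is free. We view orbital integrals as functions on $\fc_{\rs}$, extended by zero. Those coming from $\XX$ form the space $\Orb(\XX)$. A \emph{coboundary} is a sum of functions $g\Phi-\Phi$ with $g\in G$.

Let $\pi:\cU\to P$ be the space of global sections of the twist of $X$ by $\cF$. Its points are the isometries of $\cF\oplus\cO e$, respectively the pairs $(A,u)$ of a self-adjoint endomorphism and a section of $\cF$. Over $\Omega$, it is $\cU_\Omega=(M\times\XX)/J$.

Global functions on the curve are constant, so taking invariants gives a map $\cU\to\fc$. Its fiber over the image of $x\in\XX_{\rs}$ is $M$, since a regular semi-simple section provides a basis of $\cF$.

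Evaluation at $\infty$ maps $\cU$ to $GL(D\oplus C)$, respectively to $\End(D)\times D\times D^\vee$. Consider there the smooth subvariety of codimension $n$
$$X^+=\{g\mid g(\cH\oplus C)=\cH\oplus C\},\qquad\text{respectively}\qquad X^+=\{A\cH\subset\cH,\ u\in\cH\}.$$
Its preimage $Z\subset\cU$ consists of the sections that are also sections for $V\otimes\cO$. So $Z$ is the closed subset of $P\times X$ given by $gw=w$, respectively by $Bw\subset w$ and $v\perp w$. No point of $Z$ is regular semi-simple.

Pull back the cycle class of $X^+$ to a class with support in $Z$, and multiply it by $\Phi\in\Cc(X)$, viewed as a compactly supported function on $Z$. This gives a $G$-equivariant morphism
$$c:\Cc(X)[-2n]\to R\Gamma_c(\cU,\CC(n)).$$
Let $\cT=H^{2n-1}(\operatorname{Cone}c)$. There is an exact sequence of smooth $G$-representations
\begin{equation}\label{seq}
0\to H_c^{2n-1}(\cU,\CC(n))\to\cT\to\Cc(X)\overset c\to H_c^{2n}(\cU,\CC(n)).
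\end{equation}
An element $\tau\in\cT$ above $\Phi$ is a trivialization of $c(\Phi)$.

For $x\in\XX_{\rs}$, the fiber $M$ does not meet $Z$. On it, $\tau$ differs from the tautological trivialization by a class $\tau_x\in H_c^{2n-1}(M,\CC(n))$. We put
$$I_\tau(x)=\Tr_M(\tau_x).$$
The map $\tau\mapsto I_\tau$ is linear and $G$-invariant.

In general $c(\Phi)$ is not zero, because of the boundary. Call a smooth $G$-representation \emph{negligible} if each vector is killed by an element of the Bernstein center that acts by $1$ on the trivial representation. This class is stable under subquotients and extensions. Applying such central elements, one sees that
\begin{equation}\label{coinv}
\Pi'_G\cong\Pi_G\qquad\text{if $\Pi'\subset\Pi$ and $\Pi/\Pi'$ is negligible.}
\end{equation}

\begin{lem}\label{boundary}
\emph{a)} The representations $H^i_c(\cU_\partial,\CC(n))$ are negligible, and so is $H^{2n}_c(\cU,\CC(n))$.\smallskip\\
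\emph{b)} If $\tau\in H^{2n-1}_c(\cU,\CC(n))$, then $I_\tau\in\Orb(\XX)$.\smallskip\\
Both statements also hold over any closed subset of $\fc$.
\end{lem}

\begin{proof}
a) Stratify $\partial$ by $\dim U_w$. A stratum has the form $G\times^Q\Omega(U)$, where $Q$ is the stabilizer of an isotropic subspace $U$ and $\Omega(U)=\{w\mid U_w=U\}$. Let $t$ be the central element of a Levi factor of $Q$ that acts by $p^{-1}$ on $U$ and trivially on $U^\perp/U$.

Over $\Omega(U)$, the components of a fiber of $\pi$ form a locally profinite set. Both $t$ and the unipotent radical act trivially on this set and on $\Omega(U)$. Each component is a successive extension of positive Banach--Colmez spaces $\cB$. These sit in exact sequences
$$0\to W\to\cB\to N\to0.$$
Here $N$ is a vector group, and $W$ runs through the weight spaces of $\operatorname{Lie}(G)\oplus V$ that are expanded by $t$.

By (M1), the cohomology with compact support of $\cB$ is invertible. It is identified with that of $N$ by integration over $W$. So the unipotent radical acts trivially on $\pi_!\CC|_{\Omega(U)}$, and $t$ acts by the product of its moduli on the spaces $W$. This product is
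$$\delta_Q(t)\cdot|\det\nolimits_F(t|U)|>\delta_Q(t).$$

The cohomology over the stratum is therefore the normalized induction of a representation on which $t$ acts by a scalar larger than $\delta_Q^{1/2}(t)$. Every character in the cuspidal support of the trivial representation has value at most $\delta_Q^{1/2}(t)$ at $t$. The Bernstein center of $G$ acts on the induced representation through that of the Levi factor, by a finite map of Bernstein varieties \cite{Be}. So the induced representation is supported on a closed set that avoids the trivial representation, and it is negligible.

Finally, $H^{2n}_c(\cU_\Omega,\CC(n))=0$ by \eqref{cd}, because $\cU_\Omega\to\Omega$ has locally profinite fibers.

b) By a) and \eqref{coinv}, we may assume that $\tau$ comes from $\cU_\Omega$. By \eqref{cd}, integration over $J$ gives a surjection
\begin{equation}\label{surj}
H^{2n-1}_c(M,\CC(n))\otimes\Cc(\XX)\to H^{2n-1}_c(\cU_\Omega,\CC(n)).
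\end{equation}
If $\tau$ is the image of $\sigma\otimes\Xi$, then $I_\tau=\Tr_M(\sigma)\Orb(\Xi)$.

Passing to a closed subset of $\fc$ only removes components from the fibers of $\pi$, so the proof is unchanged.
\end{proof}

\begin{defn}
Let $\Phi\in\Cc(X)$. Choose $\tau\in\cT$ whose image differs from $\Phi$ by a coboundary, and put
$$\Int(\Phi)=I_\tau+\Orb(\XX).$$
\end{defn}

This is well defined. By Lemma \ref{boundary} b), the coset of $I_\tau$ is a $G$-invariant linear function on the image of $\cT$ in $\Cc(X)$. By Lemma \ref{boundary} a) and \eqref{coinv}, this image has the same coinvariants as $\Cc(X)$.

\begin{rmk}\label{rankone}
Let $n=1$. Then $P$ is a point, and $Z$ is cut out by an off-diagonal entry of $g$. Let $a$ be the upper left entry. Then $\Int(\varphi)$ consists of the invariant locally constant functions on $\wt J_{\rs}$ with bounded support that, near each diagonal matrix $g_0$, equal
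$$-\tfrac12\varphi(g_0)\log|1-a\bar a|+\text{constant}.$$
By the Gross--Keating computation in \cite[\S4.3]{M}, the deformation length studied there, multiplied by $\log q$, has this form for the test function of \cite[Theorem 1.1]{M}.
\end{rmk}

\subsection{Formal properties}
The definition also applies to the product of $X$ with a variety carrying the trivial action, and then $\Int(\Phi\otimes\beta)=\Int(\Phi)\otimes\beta$.

Let $X=\fh(V)\times V$ with $n\geq2$, and let $t_0\in F^\times$. Write $V=V_1\oplus Ee_0$ with $(e_0,e_0)=t_0$, and use the index $1$ for objects attached to $V_1$. Block matrices give $\fh(V)=X_1\times F$. Let $N\subset F^\times$ be an open subgroup on which squaring is injective. By Witt's theorem, $(B,a)\mapsto(B,ae_0)$ induces an isomorphism
\begin{equation}\label{slice}
G\times^{G_1}(X_1\times F\times N)\cong\{x\in X\mid q_0(x)\in t_0N^2\}.
\end{equation}
The same holds for $\XX$.

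\begin{lem}\label{formal}
\emph{a)} $\Int$ is linear over the locally constant functions on $\fc$.\smallskip\\
\emph{b)} $\Int$ is compatible with $G$-equivariant algebraic isomorphisms between preimages of Zariski open subsets of the quotients.\smallskip\\
\emph{c)} Let $\Phi$ be obtained from $1_K\otimes\Phi_1\otimes\beta$ by integration over $G_1$ in \eqref{slice}, where $\beta\in\Cc(F\times N)$. Then $\Orb(\Phi)=\Vol(K)\Orb(\Phi_1)\otimes\beta$, and $\Int(\Phi)$ contains $\Vol(K)\Int(\Phi_1)\otimes\beta$.
\end{lem}

\begin{proof}
The whole construction is linear over such functions, which gives a).

An isomorphism as in b) induces one between the spaces of sections. It respects $X^+$, which is the attractor of a cocharacter acting trivially on $\cH$ and with weight $-1$ on a complement. So it respects $c$ and the functions $I_\tau$.

For c), scale $u$ so that $(u,u)=t_0$. The zero locus of $\zeta(u)$ in $\cU$ is the locus where $u\in V$. There $u$ splits off a line from both $V\otimes\cO$ and $\cF$. So this locus is $G\times^{G_1}(\cU_1\times F\times N)$.

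The variety $X^+$ has codimension $n-1$ in the smooth divisor $\{u\in\cH\}$, and it is cut out there by the equations of $X_1^+$. Cycle classes are transitive, so $c(\Phi)$ arises from $1_K\otimes c_1(\Phi_1)\otimes\beta$ by integration over $G_1$, followed by the Gysin map of the section $\zeta(u)$.

We may assume that $c_1(\Phi_1)$ has a trivialization $\tau_1$. The same two operations turn it into a trivialization $\tau$ of $c(\Phi)$. On $M_K$, the section $\zeta(u)$ vanishes transversally, because the period map is \'etale. Gysin maps of smooth divisors preserve traces, so $I_\tau=\Vol(K)I_{\tau_1}\otimes\beta$. The formula for $\Orb$ is clear.
\end{proof}

\section{Analytic theory}

In this section and the next, $X=\fh(V)\times V$. Fix a non-trivial character $\psi$ of $\QQ_p$. Put $\psi_F=\psi\circ\Tr_{F/\QQ_p}$ and $\langle\ ,\ \rangle=\Tr_{E/\QQ_p}(\ ,\ )$. A hat denotes the Fourier transform in the vector variable, with kernel $\psi\langle\ ,\ \rangle$ and self-dual measure.

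The linear counterpart of $X$ is $X'=M_n(F)\times F^n\times(F^n)^\vee$. It has the quotient $\fc$, with $q_m(A,u_1,u_2)=u_2A^mu_1$. Its Fourier kernel is $\psi_F(u_2u_1'+u_2'u_1)$. Put $\eta_s=\eta|\cdot|^s$ and $\delta=\det(u_1,Au_1,\dots,A^{n-1}u_1)$. For $\Phi'\in\Cc(X')$, we define a function on $\fc_{\rs}$ by
$$O(\Phi',s)(x')=\int_{GL_n(F)}\Phi'(hx')\,\eta_s(\delta(hx'))\,dh.$$
Its value and derivative at $s=0$ are $O(\Phi')$ and $\partial O(\Phi')$.

\subsection{Fourier transform of orbital integrals}\label{FTorb}
Fix a separable monic polynomial $a$ of degree $n$. Put $R=F[\mathsf x]/(a)=\prod_iF_i$, and let $N$ be the norm of $R/F$. The index $a$ denotes the locus with characteristic polynomial $a$.

We identify $\fc_a$ with $R$ by $q_m=\Tr_{R/F}(\mathsf x^mt)$. Then $t$ is regular semi-simple if and only if $t\in R^\times$. The sign $\eta(Nt)$ decides whether $t$ comes from $X$ or from $\XX$. Each $B\in\fh(V)_a$ defines a map $t:V\to R$, and each $A\in\fh(\VV)_a$ defines a map $t:\VV\to R$.

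For $g\in L^2(R)$, put $g^\vee(\xi)=\int g(t)\psi_F(\Tr\xi t)\,dt$. Define a unitary operator $\bw$ and unbounded operators $L_i$ by
$$(\bw g)^\vee(\xi)=\eta(N\xi)|N\xi|^{-1}g^\vee(-1/\xi),\qquad(L_ig)^\vee(\xi)=-\log|\xi_i|_{F_i}\cdot g^\vee(\xi).$$
Put $L=\sum_iL_i$. The operator $\bw$ is symmetric for the pairing $\int gg'\,dt$, and it anticommutes with each $L_i$. Let $q_i$ be the residue cardinality of $F_i$. Computing the Fourier transform of $-\log|\xi_i|_{F_i}$ away from the origin gives
\begin{equation}\label{Li}
L_ig(t)=\int_{F_i^\times}g(t-z)\,d^\times z,\qquad\Vol(\cO_{F_i}^\times)=\log q_i,
\end{equation}
if $g$ is an orbital integral that vanishes near $t$.

\begin{prop}\label{analyticFT}
Let $A\in\fh(\VV)_a$. We regard functions on $R$ as locally integrable functions on $\VV$ through $t$.\smallskip\\
\emph{a)} For $\Phi\in\Cc(X_a)$, the Fourier transform on $\VV$ of $L_i\Orb(\Phi)$ is $L_i\Orb(\wh\Phi)$.\smallskip\\
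\emph{b)} Let $\gamma_V$ be the Weil index of $(v,v)$, and put $\Phi'^\sharp=\gamma_V\eta(-1)^n\wh{\Phi'}$. If $O(\Phi')=\Orb(\Phi)$, then $O(\Phi'^\sharp)=\Orb(\wh\Phi)$, and on $\VV$,
$$\partial O(\Phi'^\sharp)+\wh{\partial O(\Phi')}=L\Orb(\wh\Phi).$$
\end{prop}

\begin{proof}
For $\phi\in\Cc(V)$, let $t_*\phi$ be the density of the push-forward of $\phi\,dv$. It has bounded support and at most logarithmic singularities. The quadratic form $(\xi(B)v,v)$ has Weil index $\eta(N\xi)\gamma_V$. So Weil's formula for the Fourier transform of a character of second degree reads
$$t_*\wh\phi=\gamma_V\bw\,t_*\phi.$$
The same holds on $\VV$, with $\gamma_\VV=-\gamma_V$. By transposition,
\begin{equation}\label{transposed}
\wh{g\circ t}=-\gamma_V(\bw g)\circ t\quad\text{on }\VV,\qquad g\in L^2(R).
\end{equation}

Up to a constant, $t_*\phi$ is the orbital integral of $\phi$ for the centralizer of $B$. Integrate first over $G$ modulo this centralizer, using a compactly supported cutoff. This writes $\Orb(\Phi)$ as a finite sum of functions $t_*\phi$, compatibly with Fourier transforms. Hence $\Orb(\wh\Phi)=\gamma_V\bw\Orb(\Phi)$. Now a) follows from \eqref{transposed}.

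In the same way,
$$O(\Phi',s)(t)=\int_{R^\times}\phi_s(r,t/r)\,\eta_s(Nr)\,d^\times r$$
for a function $\phi_s\in\Cc(R^2)$ whose formation commutes with Fourier transforms. Let $\phi_s^\natural$ be its transform in the second variable. Then
$$O(\Phi',s)^\vee(\xi)=\int_{R^\times}\phi^\natural_s(r,\xi r)\,\eta_{s+1}(Nr)\,d^\times r.$$
Passing to $\wh{\Phi'}$ replaces $\phi_s^\natural(x,y)$ by $\phi_s^\natural(-y,x)$. So for $s$ near $0$,
$$O(\Phi'^\sharp,s)^\vee(\xi)=\gamma_V|N\xi|^{-s}\,\big(\bw\,O(\Phi',s)\big)^\vee(\xi).$$
At $s=0$ this is the first claim of b). The derivative is
$$\partial O(\Phi'^\sharp)=\gamma_V\bw\,\partial O(\Phi')+L\Orb(\wh\Phi),$$
and \eqref{transposed} gives the second claim.
\end{proof}

\subsection{A uniqueness theorem}
Write $vv^*$ for the endomorphism $(\,\cdot\,,v)v$. For $\lambda\in F$, consider the automorphisms
$$\nu_\lambda(B,v)=(B+\lambda vv^*,v),\qquad\nu_\lambda(A,u_1,u_2)=(A+\lambda u_1u_2,u_1,u_2)$$
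from \cite{AGRS}. They are equivariant, they induce the same map on $\fc$, and the second preserves $\delta$.

\begin{thm}\label{generation}
Let $\cK\subset\Cc(X)$ be a subspace that contains the coboundaries and the functions supported on $q_0\neq0$. Assume that $\cK$ is stable under $\Phi\mapsto\wh\Phi$, under all $\nu_\lambda$, and under multiplication by locally constant functions on $\fc$. Then $\cK=\Cc(X)$.
\end{thm}

We need a special case of a result of Sun--Zhu \cite{SZ}, and include its proof.

\begin{lem}\label{rigid}
Let $\Theta$ be a distribution on $V$ such that $\Theta$ and $\wh\Theta$ are supported on a finite union of isotropic subspaces $W_i$. Then $\Theta$ is a linear combination of Haar measures on those $W_i$ that are Lagrangian.
\end{lem}

\begin{proof}
Let $\Delta_v$ be translation by $v$ minus the identity. The hypothesis on $\wh\Theta$ gives $\prod_i\Delta_{v_i}\Theta=0$ for all $v_i\in W_i^\perp$. Note that $x+W_i^\perp\subset W_k$ is possible only if $W_i=W_k$ is Lagrangian and contains $x$.

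Suppose that $x$ lies in no Lagrangian $W_i$. For generic $v_i$, all translates of $x$ by non-empty sums of the $v_i$ then lie outside $\Supp\Theta$. So $\Theta$ vanishes near $x$. The same applies to $\wh\Theta$, so we may assume that all $W_i$ are Lagrangian.

Now fix $v_1$ and choose the other $v_i$ generically. This shows that $\Theta$ is translation invariant on $W_1\setminus\bigcup_{i\neq1}W_i$, and likewise for the other indices. After subtracting Haar measures, $\Theta$ is supported on the pairwise intersections, and $\wh\Theta$ is still supported on $\bigcup W_i$. These intersections are smaller than every $W_i^\perp$, so generic translations show that $\Theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generation}]
\emph{Step 1: Reduction to one distribution.}
The Weil representation of $SL_2(F)$ in the vector variable is generated by the Fourier transform and the multiplications by $\psi_F(bq_0)$. So it acts on $\mathcal Q=\Cc(X)/\cK$. The multiplications act trivially on $\mathcal Q$, hence so does $SL_2(F)$. Thus the Fourier transform and the dilations $v\mapsto zv$, $z\in F^\times$, act by scalars.

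Conjugating by a dilation shows that $\nu_\lambda$ and $\nu_{z^2\lambda}$ agree on $\mathcal Q$. So do the multiplications by $\beta(q_m)$ and $\beta(z^2q_m)$, for locally constant $\beta$. Letting $z\to0$, we see that $\nu_\lambda$ acts trivially and that $\mathcal Q$ is supported where all $q_m$ vanish.

If $\mathcal Q\neq0$, then it has a non-zero fiber at some characteristic polynomial $a$, not necessarily separable. So there is a non-zero distribution $\Theta$ on $X$, supported on $X_a$, that is invariant under $G$ and all $\nu_\lambda$ and is an eigenvector of the Fourier transform. We derive a contradiction.

\emph{Step 2: The support.}
Let $\mathfrak o\subset\fh(V)_a$ be a geometric conjugacy class of maximal dimension among those meeting the projection of $\Supp\Theta$. Then $\mathfrak o\times V$ meets $\Supp\Theta$ in an open subset, and we restrict $\Theta$ to it. By Frobenius reciprocity, this restriction is given by distributions $\Theta_B$ on $V$, for $B\in\mathfrak o$. They are again Fourier eigenvectors.

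If $v\in\Supp\Theta_B$, then $B+\lambda vv^*\in\mathfrak o$ for all but finitely many $\lambda$. So $vv^*$ is tangent to $\mathfrak o$, and $(Yv,v)=0$ for all $Y$ in the algebra $\mathcal A=\End_{E[B]}(V)$. This algebra is stable under adjoints, so $\mathcal Av$ is isotropic.

Write $V=\bigoplus V_i$ as a sum of cyclic primary $E[B]$-modules. Any $\mathcal A$-submodule $W$ is the sum of the $W\cap V_i$, so there are only finitely many. By Lemma \ref{rigid}, $\Theta_B$ is a combination of Haar measures on Lagrangian $\mathcal A$-submodules. Fix a pair $(B,W)$ with non-zero coefficient.

\emph{Step 3: The orbit of $(B,W)$.}
Let $Q\subset G$ and $\fq\subset\fh(V)$ be the stabilizers of $W$. Let $\fn$ be the kernel of $\fq\to\End_E(W)$. It is spanned by the $vv^*$ with $v\in W$. Let $\mathfrak s\subset\fq$ be the preimage of the conjugacy class of $B|_W$. We claim that the geometric $Q$-orbit $\mathfrak s^\circ$ of $B$ is Zariski open in $\mathfrak s$.

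Comparing dimensions, we have to show that
$$\dim\End_{E[B]}(V)=\dim\End_{E[B]}(W)+\dim\End_{E[B]}(V/W),$$
the two terms on the right being equal by duality. Let $m_i$ and $l_i$ be the lengths of $V_i$ and $W\cap V_i$. Suppose that $V_i$ and $V_k$ belong to the same prime and that $m_i\leq m_k$. The algebra $\mathcal A$ contains an injection $V_i\to V_k$ and a surjection $V_k\to V_i$. So $l_i\leq l_k$ and $m_i-l_i\leq m_k-l_k$. Hence
$$\min(m_i,m_k)=\min(l_i,l_k)+\min(m_i-l_i,m_k-l_k),$$
and summing proves the claim.

\emph{Step 4: The contradiction.}
Choose a compact subgroup $K_0$ with $G=K_0Q$. The part of $\Theta$ that belongs to the geometric orbit of $(B,W)$ has the form
$$\Phi\mapsto\int_{K_0}\int_{\mathfrak s^\circ}\int_W\Phi(k\cdot(B',v))\,\rho(B')\,dv\,dB'\,dk.$$
Here $dB'$ is the product of the invariant measure on $\mathfrak s/\fn$ and a Haar measure on $\fn$, and $\rho\neq0$ is locally constant. Invariance under $G$ means that
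\begin{equation}\label{rho}
\rho(hB'h^{-1})=|\det\nolimits_F(h|W)|^{-1}\rho(B'),\qquad h\in Q.
\end{equation}

The parts for different orbits of pairs are mutually singular, and a generic $(B',v)$ determines its Lagrangian. Moreover $\nu_\lambda$ preserves $\mathfrak s\times W$ and the measure $dv\,dB'$, and similarly for the other parts. So $\rho(B'+\lambda vv^*)=\rho(B')$ almost everywhere, and then wherever both sides are defined. Thus $\rho$ is $\fn$-invariant almost everywhere.

Now let $h\in Q$ act on $W$ by the scalar $p$. It acts trivially on $\fq/\fn$, so \eqref{rho} forces $\rho=0$.
\end{proof}

\section{Fourier transform of intersection numbers}

This section proves the geometric counterpart of Proposition \ref{analyticFT} b).

\begin{thm}\label{functional}
There is a $G$-equivariant endomorphism $\tau\mapsto\wh\tau$ of $\cT$, lying above $\Phi\mapsto\wh\Phi$, with the following property. If $\tau$ lies above $\Phi$ and $A\in\fh(\VV)$ has separable characteristic polynomial, then $I_\tau(A,\cdot)$ is locally integrable on $\VV$, and
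\begin{equation}\label{FE}
I_{\wh\tau}(A,\cdot)+\wh{I_\tau(A,\cdot)}=L\Orb(\wh\Phi).
\end{equation}
\end{thm}

\subsection{Green functions on Banach--Colmez spaces}\label{green}
Fix a geometric point $w$ of $P$, and let $U=U_w$. Define two subspaces of $\Cc(V)$, which are interchanged by the Fourier transform:
$$S_1(w)=\{\phi\mid\phi|_{U^\perp}=0\},\qquad S_2(w)=\Big\{\phi\ \Big|\ \int_U\phi(v+v')\,dv'=0\text{ for all }v\Big\}.$$
The annihilator of their sum consists of the $U$-invariant distributions supported on $U^\perp$. Hence
\begin{equation}\label{S12}
\Cc(V)/(S_1(w)+S_2(w))=\begin{cases}0&\text{if }w\in\Omega,\\ \Cc(U^\perp/U)&\text{if }w\in\partial,\end{cases}
\end{equation}
where the second identification is integration over $U$.

Let $\cB$ be the Banach--Colmez space of sections of $\cE$. There is an exact sequence $0\to V\to\cB\to\cL\to0$, whose last map we again call $\zeta$. The identity component $\cB^\circ$ is the space of sections of $\cE_+$, and $\cB/\cB^\circ=V/U$.

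By \cite[Theorem B]{SW1}, $\cB^\circ$ is the universal cover of a one-dimensional formal $p$-divisible group with rational Tate module $U$. So for a lattice $\Lambda\subset U$, the quotient $\cB^\circ/\Lambda$ is an open disc. Let $z_\Lambda$ be a coordinate on it that vanishes at $0$. Units on an open disc are constant in $\Gm$. So for $\Lambda'\subset\Lambda$, the class $[z_\Lambda(b)]$ equals $\sum_{v\in\Lambda/\Lambda'}[z_{\Lambda'}(b-v)]$ up to a constant.

By \cite[Theorem 5.1.4]{SW1}, the formal group is isomorphic to the Honda group modulo some $p^\varepsilon$. This identifies $\cB^\circ$ with a perfectoid open disc with coordinate $z$. For $b\neq0$, put $k(b)=[z(b)]\in\Gm\otimes\CC$. Up to a positive scalar, the even function $k$ depends only on $\cB^\circ$.

On the Honda group of height $h$, multiplication by $p$ is $z\mapsto z^{p^h}$. So in suitable coordinates, $[z_{p^m\Lambda}(b)]=p^{-mh}k(b)$ for $m\gg0$, locally uniformly in $b\neq0$. With the corresponding Haar measure on $U$, put
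$$T\phi(b)=\int_{V\cap(b+\cB^\circ)}\phi(v)\,k(b-v)\,dv,\qquad\phi\in\Cc(V),\quad b\notin\Supp\phi.$$
Near $v\in V$, this function has the singularity $\phi(v)[\zeta(b)]$.

If $\phi\in S_2(w)$, then $T\phi(b)=\sum_v\phi(v)[z_\Lambda(b-v)]$ for all small $\Lambda$, where $v$ runs through $(V\cap(b+\cB^\circ))/\Lambda$. The coefficients add up to zero, so the sum vanishes near the boundary of the disc. Thus $T\phi$ is a compactly supported trivialization of the class of the divisor $\zeta=0$, weighted by $\phi$.

\begin{lem}\label{selfdual}
Let $y$ be a geometric point of $M$ above $w$, so that $\VV\subset\cB$. For $\phi\in S_1(w)\cap S_2(w)$, the Fourier transform of $T\phi|_\VV$ is $T\wh\phi|_\VV$.
\end{lem}

\begin{proof}
Both functions are locally constant with compact support, since $\phi$ and $\wh\phi$ lie in $S_2(w)$ and vanish on $V\cap\VV=U^\perp$.

Let $\chi$ be a character of $V$ that is non-trivial on $U$. For large lattices $\Lambda'\subset V$, the function $\chi1_{\Lambda'}$ lies in $S_2(w)$, and $T(\chi1_{\Lambda'})$ stabilizes on every bounded subset of $\cB$. Call the limit $\Psi_\chi$. It satisfies $\Psi_\chi(b+v)=\chi(v)\Psi_\chi(b)$, it is regular off $V$, and it has the singularity $[\zeta]$ at $0$. These properties characterize it. Indeed, the difference of two such functions is constant on each component of $\cB$, and it transforms under $U$ by a non-trivial character.

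Let $\Psi$ be the function obtained in this way from $\psi$ and the inclusion $\cO\subset\cO(\infty)$ on the curve for $\QQ_p$. For $v'\in V\setminus U^\perp$, the pairing $\langle\,\cdot\,,v'\rangle$ maps $\cB$ to the sections of $\cO(\infty)$. It maps $V$ to $\QQ_p$ and induces an isomorphism on the quotients. By the characterization,
$$\Psi_{\psi\langle\cdot,v'\rangle}(b)=\Psi\langle b,v'\rangle.$$
Fourier inversion now gives, for $u'\in\VV\setminus V$,
$$T\wh\phi(u')=\int_V\phi(v)\,\Psi\langle u',v\rangle\,dv.$$

The bundle $\cE$ is also a modification of $\VV\otimes\cO$, at $\overline\infty$. So the same discussion applies to $\VV\subset\cB$, with a positive multiple of the same function $k$. It shows that the stable integral
$$\int_{\VV\cap(v+\cB^\circ)}\psi\langle u,u'\rangle\,k(v-u)\,du$$
is a positive constant times $\Psi\langle v,u'\rangle$.

Compute $\wh{T\phi}(u')$ as an integral over a large lattice in $\VV$, and apply Fubini's theorem on the group $\{(v,u)\in V\times\VV\mid u-v\in\cB^\circ\}$. We obtain
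$$\wh{T\phi}(u')=\kappa\int_V\phi(v)\,\Psi\langle v,u'\rangle\,dv=\kappa\,T\wh\phi(u')$$
with $\kappa>0$ independent of $\phi$ and $u'$. By local constancy this holds on all of $\VV$. Applying it four times shows that $\kappa=1$, unless all these functions vanish.
\end{proof}

\subsection{Construction of $\wh\tau$}
Write $\cU=\cU_\fh\times_P\cU_V$. Then $\pi_!\CC=\cP_\fh\otimes\cP_V$, and $c$ is the product of two maps $c_\fh$ and $c_V$. The second one is a morphism
$$c_V:\cS\to\cP_V(1)[2],$$
where $\cS$ is the constant sheaf $\Cc(V)$ on $P$. We describe $\cP_V$ in terms that are symmetric under the Fourier transform. All constructions take place on $[P/G]$, so they are equivariant.

The condition $\phi\in S_1(w)$ is open in $w$. So the spaces $S_1(w)$ and $S_2(w)$ are the stalks of subsheaves $\cS_1,\cS_2\subset\cS$. Put $\cS_{12}=\cS_1\cap\cS_2$.

On $\cS_1$, the map $c_V$ has the tautological null-homotopy. To treat $\cS_2$, let $\pi':\cB\to P$ be the family of the spaces $\cB$. It contains $\cU_V$ as a closed subspace, and $c_V$ factors through the class of $\zeta=0$ in $\pi'_!\CC(1)[2]$. By (M1), this complex is concentrated in degree $0$, with stalks $\Cc(V/U_w)$. The map from $\cS$ is integration over $U_w$. So its restriction to $\cS_2$ has a unique null-homotopy. At a geometric point, this null-homotopy is $T$.

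Let $\cC$ be the cone of the sum map $\cS_1\oplus\cS_2\to\cS$. Its cohomology sheaves are $\cS_{12}$ in degree $-1$ and $\cS/(\cS_1+\cS_2)$ in degree $0$. The two null-homotopies extend $c_V$ to $\cC$.

Over $w\in\partial$, the fiber of $\cU_V$ is the union of the components of $\cB$ indexed by $U^\perp/U$. So $\cP_V(1)[2]|_\partial$ is concentrated in degree $0$, with stalks $\Cc(U^\perp/U)$. In particular, the space of maps from $\cS_{12}[1]$ to it is contractible. We obtain a canonical commutative square
$$\begin{array}{ccc}
\cS_{12}[1]&\longrightarrow&\cC\\
\big\downarrow&&\big\downarrow\\
j_!j^*\cP_V(1)[2]&\longrightarrow&\cP_V(1)[2].
\end{array}$$
By \eqref{S12}, it induces an isomorphism on the cones of the rows. So it is a push-out.

The Fourier transform acts on $\cC$, interchanging $\cS_1$ and $\cS_2$. The sheaf $\cS_{12}$ is embedded by $\phi\mapsto(-\phi,\phi)$, so the induced action on it is \emph{minus} the Fourier transform. The sheaf $j^*\cP_V$ has stalks $\Cc(\VV)$, and we let minus the Fourier transform act on it as well.

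After a shift, the left vertical arrow is a map of sheaves in degree $0$. On geometric stalks over $\Omega$, it is $\phi\mapsto T\phi|_\VV$. By Lemma \ref{selfdual}, it commutes with the two actions, up to a unique homotopy. So we get an endomorphism of the push-out, and hence of $\cP_V$. It has three properties:
\begin{itemize}
\item[(i)] It is compatible, through $c_V$, with the Fourier transform on $\cS$.
\item[(ii)] This compatibility interchanges the null-homotopies on $\cS_1$ and $\cS_2$.
\item[(iii)] Over $\Omega$, it is minus the Fourier transform.
\end{itemize}
We tensor it with the identity of $\cP_\fh$. By (i), the result acts on the cone of $c$, and this defines $\tau\mapsto\wh\tau$.

\subsection{Points with complex multiplication}
Let $A\in\fh(\VV)$ have separable characteristic polynomial $a$, and use the notation of \S\ref{FTorb}. Write $\VV=\bigoplus\VV_i$ according to $R=\prod F_i$. A root $\alpha\in C$ of $a$ belongs to one factor $F_i$. We call $\alpha$ and $i$ \emph{inert} if $E_i=F_i\otimes_FE$ is a field, and \emph{split} otherwise.

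For $B\in\fh(V)_a$, let $w_\alpha(B)$ be the eigenline for $\alpha$. The corresponding subspace $U$ is a primary component of the $E[B]$-module $V$. It is non-degenerate if $\alpha$ is inert, and isotropic if $\alpha$ is split.

Consider the points of $M$ where $A$ preserves $\cH$ and acts on $\cL$ by $\alpha$. At such a point, $A$ defines an element $B\in\fh(V)_a$, and $w=w_\alpha(B)$. So there are none if $\alpha$ is split.

If $\alpha$ is inert, these points form a fiber of the period map. It is not empty. Indeed, modify the $E_i$-line bundle $\VV_i\otimes\cO$ at the point given by $\alpha$ and at its conjugate. This gives $V_i\otimes\cO$, where $V_i$ is the other hermitian $E_i$-line, and $V_i\oplus\bigoplus_{l\neq i}\VV_l\cong V$. Let $y_\alpha$ be a point of this $G$-torsor.

\begin{lem}\label{CM}
Let $\alpha$ be inert, and let $T$ and $B$ be attached to $y_\alpha$. For $\Phi\in\Cc(X_a)$, put $\phi_g(v)=\Phi(gBg^{-1},gv)$. If $(A,u)$ is regular semi-simple, then
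$$\int_G-\log|T\phi_g(u)|\,dg=\frac1{[F_i:F]}\,L_i\Orb(\Phi)(t(u)).$$
Here $-\log|\cdot|$ is extended linearly to $\Gm\otimes\CC$.
\end{lem}

\begin{proof}
The bundle $\cE_+$ is a line bundle of degree $1$ on the curve for $E_i$. On the curve for $F_i$ it becomes $\cO(1/2)$. Its endomorphisms there form the quaternion division algebra $E_i\oplus E_i\mathbf j$ over $F_i$.

The spaces $V_i$ and $\VV_i$ consist of the sections that vanish at one of two conjugate points. So $\mathbf jV_i=\VV_i$. Let $\iota\in E^\times$ have trace zero. The form $t(b)$ is a fixed multiple of $b\wedge\iota b$, and $\mathbf j$ anticommutes with $\iota$. Hence $t(\mathbf jb)=-\Nrd(\mathbf j)\,t(b)$.

Fix $0\neq v_0\in V_i$. For $u_i\in\VV_i$ and $v\in V_i$, write $u_i-v=dv_0$ with a quaternion $d$. By what we just said,
$$t(v)-t(u_i)=\Nrd(d)\,t(v_0).$$
The space $\cB^\circ$ is the universal cover of the formal $\cO_{F_i}$-module of height $2$, so $d$ multiplies $\log|z|$ by $|\Nrd d|_{F_i}^{-1}$. Therefore $-\log|k(u_i-v)|$ is proportional to $|t(u_i)-t(v)|_{F_i}^{-1}$.

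Write $u=u_i+u^i$ with $u^i\in\bigoplus_{l\neq i}\VV_l\subset V$. Normalize $dv$ on $V_i$ so that $t_*(dv)/|t|_{F_i}$ is the restriction of the measure $d^\times z$ of \eqref{Li}. Then there is a constant $\kappa$ with
$$-\log|T\phi(u)|=\kappa\int_{V_i}\frac{\phi(v+u^i)}{|t(u_i)-t(v)|_{F_i}}\,dv$$
for all $\phi\in\Cc(V)$.

To find $\kappa$, let $u_i\to0$. The non-zero values of $t$ on $V_i$ form a coset of index two in $F_i^\times$, so the right side is $-\frac\kappa2\phi(u^i)\log|t(u_i)|_{F_i}+O(1)$. The left side is
$$-\phi(u^i)\log|\zeta(u_i)|+O(1)=-\frac{\phi(u^i)}{2[F_i:F]}\log|t(u_i)|_{F_i}+O(1).$$
So $\kappa=[F_i:F]^{-1}$. Now integrate over $G$ and use \eqref{Li}. The values of the $i$-th coordinate outside $t(V_i)$ do not contribute, since they give points that come from $\XX$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{functional}]
Let $\cT_a$ be defined like $\cT$, with $\cU_a$ and $X_a$ in place of $\cU$ and $X$. All terms in \eqref{FE} make sense for $\tau\in\cT_a$, and they depend only on the class of $\tau$ in $(\cT_a)_G$. We verify \eqref{FE} for two kinds of elements and then show that they span these coinvariants.

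\emph{First kind:} Let $\tau\in H_c^{2n-1}(\cU_a,\CC(n))$, so that $\Phi=0$. By Lemma \ref{boundary}, we may assume that $\tau$ is the image of some $\sigma\otimes\Xi$ under \eqref{surj}. By (iii), $\wh\tau$ is the image of $-\sigma\otimes\wh\Xi$. The Fourier transform of $\Orb(\Xi)(A,\cdot)$ is $\Orb(\wh\Xi)(A,\cdot)$, so \eqref{FE} holds.

\emph{Second kind:} Let $S_0\subset\Cc(X_a)$ consist of the $\Phi$ with $\Phi(B,\cdot)\in S_1(w)+S_2(w)$ for all $B$ and all eigenlines $w$ of $B$. For $\Phi\in S_0$ and each root $\alpha$, choose a decomposition in $\Cc(X_a)$,
$$\Phi=\Phi^1_\alpha+\Phi^2_\alpha,\qquad\Phi^r_\alpha(B,\cdot)\in S_r(w_\alpha(B)).$$
This is possible because these conditions are open in $B$.

Over $a$, the support of $c_\fh$ is the disjoint union of the graphs of the maps $w_\alpha$. So $c(\Phi)$ is the sum over $\alpha$ of the Gysin images of the classes $c_V(\Phi(B,\cdot))$ on these graphs. The null-homotopies on $\cS_1$ and $\cS_2$ thus define a trivialization $\tau$ of $c(\Phi)$. By (ii), $\wh\tau$ is defined in the same way by the decompositions $\wh\Phi=\wh\Phi^2_\alpha+\wh\Phi^1_\alpha$.

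Consider the fiber $M$ over $(A,u)$. There the equation $A\cH\subset\cH$ has only simple zeros, since $a$ is separable and the period map is \'etale. These zeros are the orbits $Gy_\alpha$. The null-homotopy on $\cS_1$ is the tautological one, and the one on $\cS_2$ differs from the tautological one by $T$. Lemma \ref{CM} gives
$$I_\tau=\sum_{\alpha\text{ inert}}\frac{L_i\Orb(\Phi^2_\alpha)}{[F_i:F]},\qquad I_{\wh\tau}=\sum_{\alpha\text{ inert}}\frac{L_i\Orb(\wh\Phi^1_\alpha)}{[F_i:F]}.$$
By Proposition \ref{analyticFT} a), the left side of \eqref{FE} is $\sum_{i\text{ inert}}L_i\Orb(\wh\Phi)$. If $i$ is split, then $\eta(Nt)$ does not depend on $t_i$, so $L_i\Orb(\wh\Phi)$ vanishes on $\VV$ by \eqref{Li}. This proves \eqref{FE} for $\tau$.

\emph{Spanning:} The two kinds span the kernel of $\cT_a\to\Pi:=\Cc(X_a)/S_0$. The representation $\Pi$ is a finite sum of compact inductions from the centralizers of elements $B$. By \eqref{S12}, each inducing representation embeds into a finite sum of spaces $\Cc(U^\perp/U)$.

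The centralizer of $B$ is commutative. For each $U$, it contains an element that acts by $p$ on $U$ and trivially on $U^\perp/U$. This element acts on the corresponding summand by its modulus on $U$, which is not $1$. Hence $\Pi_G=0$.

By \eqref{seq} and Lemma \ref{boundary} a), the image of $\cT_a$ in $\Pi$ has negligible cokernel. By \eqref{coinv}, the coinvariants of this image vanish as well. So the kernel surjects onto $(\cT_a)_G$.
\end{proof}

\section{The Arithmetic Transfer identity}

\subsection{Arbitrary test functions}
We first treat $X=\fh(V)\times V$.

\begin{thm}\label{semilie}
For every $\Phi\in\Cc(X)$, there is $\Phi'\in\Cc(X')$ such that $O(\Phi')=\Orb(\Phi)$ on $\fc_{\rs}$ and such that the restriction of $\partial O(\Phi')$ to $\XX_{\rs}$ lies in $\Int(\Phi)$.
\end{thm}

\begin{proof}
We use induction on $n$. Let $\cK$ be the space of all $\Phi$ for which the statement holds. We check the hypotheses of Theorem \ref{generation}.

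Coboundaries lie in $\cK$, with $\Phi'=0$. By Lemma \ref{formal} a) and b), $\cK$ is stable under the functions on $\fc$ and under $\nu_\lambda$.

Let $\Phi$ be supported on $q_0\neq0$. If $n=1$, then its support misses $Z$, so $0\in\Int(\Phi)$. We take $\Phi'$ supported over the compact open set $q_0(\Supp\Phi)\subset\fc_{\rs}$, with the required orbital integrals.

If $n\geq2$, then modulo coboundaries, $\Phi$ is a sum of functions as in Lemma \ref{formal} c). Choose $\Phi_1'$ for $\Phi_1$ by induction. The decomposition \eqref{slice} also holds for $X'$, and on the slice, $\delta=\pm a^n\delta_1$ with $a\in N$. So there is $\Phi'$ with
$$O(\Phi',s)=\Vol(K)\,O(\Phi_1',s)\otimes|a|^{ns}\beta.$$
Since $O(\Phi'_1)$ vanishes on $\XX_1$, Lemma \ref{formal} c) shows that $\Phi\in\cK$.

Finally, let $\Phi\in\cK$, with corresponding function $\Phi'$. After changing $\Phi$ by a coboundary, there is $\tau\in\cT$ above it. Then $\partial O(\Phi')=I_\tau+\Orb(\Xi)$ on $\XX_{\rs}$, for some $\Xi\in\Cc(\XX)$. Subtracting \eqref{FE} from Proposition \ref{analyticFT} b) gives
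$$O(\Phi'^\sharp)=\Orb(\wh\Phi),\qquad\partial O(\Phi'^\sharp)|_{\XX_{\rs}}=I_{\wh\tau}-\Orb(\wh\Xi)$$
wherever the characteristic polynomial is separable.

All these functions are locally constant on the regular semi-simple locus. For $I_{\wh\tau}$ this holds by (M2), because $\cU\to\fc$ is locally a product with $M$ over the image of $\XX_{\rs}$. So the identities hold on the whole regular semi-simple locus, and $\wh\Phi\in\cK$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\iota\in E^\times$ have trace zero and let $z\in E$ have norm one. Consider the Cayley transform
$$g\mapsto\iota(z+g)(z-g)^{-1}.$$
It identifies the loci $\det(z-g)\neq0$ in $\wt G$, $\wt J$ and $S(F)$ with invariant open subsets of $X\times F$, $\XX\times F$ and $X'\times F$. It is equivariant and respects matching. The function $\delta$ pulls back to a constant multiple of $\det(z-\gamma)^{-n}\det(e,\gamma e,\dots,\gamma^ne)$. So the transfer factors differ by a locally constant invariant function, which we absorb into $f$.

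As $z$ varies, these loci cover $\wt G$. Decompose $\varphi$ by a partition of unity on the quotient, and apply Theorem \ref{semilie} and Lemma \ref{formal} a), b) to each piece. We get a transfer $f_0$ of $(\varphi,0)$ such that
$$I-\omega\,\dOrb(f_0)=\Orb(\varphi_1)\quad\text{on }\wt J_{\rs}$$
for some $\varphi_1\in\Cc(\wt J)$.

We remove the error term as in \cite[\S3.1]{M}. By smooth transfer \cite[Theorem 2.6]{Z14}, there is $f_1$ with $\omega\Orb(f_1)=\Orb(\varphi_1)$ on $\wt J_{\rs}$. Choose $h\in GL_n(F)$ with $|\det h|\neq1$, and put
$$f_2(\gamma)=\frac{f_1(\gamma)-\eta(\det h)f_1(h\gamma h^{-1})}{\log|\det h|}.$$
Then $\Orb(f_2)=0$ and $\dOrb(f_2)=\Orb(f_1)$. So $f=f_0+f_2$ has the required properties.
\end{proof}

\subsection{Regular models}
We now prove Theorem \ref{models}. From here on, $X=\wt G$. Put $\varphi_0=1_{Kh_1\wt Kh_2^{-1}}$, which is invariant under conjugation by $K_2$. The plan is to extend the class $c(\varphi_0)$ over an integral model of a Shimura variety, and to compare the two ends of that model.

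\smallskip
\emph{Step 1: A morphism on $\Bun_G$.}
The space $\cU$ depends only on $\cF$. So it descends to the open substack of $\Bun_G$ that is the image of $P$. Let $\cP=\pi_!\CC$ on this substack, and let $j$ now denote the inclusion of its semistable stratum. We claim that for every vector space $W$,
\begin{equation}\label{ext}
R\Hom(\cP,W)\cong R\Hom(j_!j^*\cP,W).
\end{equation}

Let $i_b$ be an unstable stratum, and let $d$ be the dimension of the identity component of its automorphism group. By \cite[Proposition 2.6 and Theorem 3.1]{S2}, $\Bun_G$ is cohomologically smooth with trivial dualizing complex, the stratum is cohomologically smooth of dimension $-d$, and sheaves on the stratum are smooth representations with coefficients in motives over $\overline{\mathbb F}_p$. So $i_b^!W$ is a representation tensored with $\CC(-d)[-2d]$.

The identity component of the isometry group of $\cF\oplus\cO e$ has dimension $d+\deg\cE_+=d+1$. So $i_b^*\cP$ is a representation tensored with $\CC(-d-1)[-2d-2]$. Since $\overline{\mathbb F}_p^\times$ is torsion, $R\Gamma(\overline{\mathbb F}_p,\CC(1))=0$. Hence $R\Hom(i_b^*\cP,i_b^!W)=0$, which proves \eqref{ext}.

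By \eqref{ext}, the orbital integral $\Cc(\wt J)\to\Orb(\wt J)$ extends uniquely to a morphism
$$\ev:\cP\to\Orb(\wt J)$$
to the constant sheaf. Let $\ev_g:\cP\to\CC$ be its composition with evaluation at $g\in\wt J_{\rs}$. By uniqueness, $\ev_g$ is restriction to the fiber of $\cU\to\fc$ over $g$, followed by integration over $J$.

\smallskip
\emph{Step 2: Global models.}
Choose a CM extension of a totally real field other than $\QQ$ that has $E/F$ as a completion. Choose a global hermitian space with completion $V$, of signature $(n-1,1)$ at one infinite place and definite at the others. Add a definite line with completion $Ee$.

Consider the flat PEL models of the two unitary Shimura varieties for $\Lambda$ and $\wt\Lambda$. They parametrize polarized abelian schemes $\mathsf A$ and $\wt{\mathsf A}$ with CM action, after an auxiliary CM abelian scheme $\mathsf A_0$ has been fixed over a finite extension $O$ of $\cO_{\breve E}$. By \cite[Theorem 6.30]{RZ} and \cite[\S\S5--6]{LMZ}, their completions along the basic loci are finite unions of discrete quotients of the Rapoport--Zink spaces, base changed to $O$.

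Blow up the centers that define $\cN$ and $\wt\cN$. We obtain projective flat $O$-schemes $\bS$ and $\wt\bS$. Put $\bY=\bS\times\wt\bS$. Let $\bZ_i\subset\bY$ be the closure of the smaller Shimura variety of level $K_i$, embedded by $(1,h_i)$.

The generic fiber of $\bZ_i$ carries a quasi-isogeny $f_i:\mathsf A\times\mathsf A_0\to\wt{\mathsf A}$. Quasi-isogenies with bounded denominator that respect the polarizations and the level away from $p$ form a finite unramified scheme over $\bY$. If that level is small enough, this scheme is a closed subscheme, by rigidity. We assume this, so that $f_i$ extends over $\bZ_i$.

The completion of $\bZ_2$ along its basic locus is $\coprod_r\Gamma_r\backslash\cZ_{2,O}$, for finitely many cocompact lattices $\Gamma_r\subset J$. Put $m=\sum_r\Vol(\Gamma_r\backslash J)>0$.

The extension $O$ may be ramified, so $\bY$ need not be regular. Still, $\cO_{\bZ_1}$ is a perfect complex on $\bY$. Indeed, let $\Sigma\subset\bS$ be the image of the locus where this fails. It is closed, it lies in the special fiber, and it is stable under the prime-to-$p$ Hecke correspondences. It contains no basic point, because $\cN\times\wt\cN$ is regular.

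Suppose that $\Sigma\neq\emptyset$, and take $x\in\Sigma$ in a minimal Newton stratum. By \cite[Theorems 1.3 and 2.2]{Oo}, the points of $\Sigma$ with the same $p$-divisible group as $x$ form a closed set on which the ample Hodge bundle is torsion. So this set is finite, and $x$ has a finite Hecke orbit. The reductive group of self-quasi-isogenies of $x$ is then cocompact in the unitary group at every $\ell\neq p$, so it has full dimension. This makes $x$ basic, a contradiction.

\smallskip
\emph{Step 3: The integral class.}
Let $\bZ^{\an}$ be the compact Berkovich space of $\bZ_2\otimes\cO_C$ over the segment $\mathcal M(\cO_C)$. Its fibers over the two end points are the special fiber and the generic fiber $\bZ_C$. Define $\bY^{\an}$ likewise. By the universal property of algebraic motives \cite{DG}, their classes and trace maps pull back to these spaces, compatibly with $f^*$, $f_!$ and $\otimes$.

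The Dieudonn\'e crystals of $\mathsf A$ and $\mathsf A_0$ define a hermitian bundle $\cF$ over $\bZ^{\an}$. On $\bZ_C$, it is the pull-back of the bundle of Section 2 under the Hodge--Tate map $\bZ_C\to[P/K_2]$. Let $\cU_\bZ\to\bZ^{\an}$ be the space of isometries of $\cF\oplus\cO e$.

Over a perfectoid ring $R$ with pseudo-uniformizer $\varpi\mid p$, such an isometry is the same as a self-quasi-isogeny of $\wt{\mathsf A}[p^\infty]$ over $R^\circ/\varpi$ that respects the extra structure and is trivial at the other $p$-adic places. This uses $f_2$ and the full faithfulness of the Dieudonn\'e functor \cite[Theorem A]{SW1}. Modify $\wt{\mathsf A}$ modulo $\varpi$ by this quasi-isogeny, and lift the result by the Serre--Tate theorem, keeping the $p$-divisible group. As in the construction of Igusa stacks \cite{MZh}, this defines a map
$$\mathbf a:\cU_\bZ\to\bY^{\an},\qquad(\mathsf A,\wt{\mathsf A},g)\mapsto(\mathsf A,g\wt{\mathsf A}).$$
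It lands in the flat model, because the $p$-divisible group is unchanged. Over the tube of the basic locus, it is given by the action of $\wt J$. So it lifts to the blow-up over this tube, by equivariance. It also lifts off the basic locus, where the blow-up is an isomorphism. These two open sets cover $\bZ^{\an}$.

On $\mathbf a^{-1}(\bZ_1)$, there are two quasi-isogenies $\mathsf A\times\mathsf A_0\to g\wt{\mathsf A}$ modulo $\varpi$. One is $f_1$, and the other comes from $f_2$ and the modification. Let $Z^\natural$ be the locus where they agree. It is open and closed in $\mathbf a^{-1}(\bZ_1)$, by rigidity.

A point of $Z^\natural$ is a point of $\bZ_1\times_\bS\bZ_2$ together with an isomorphism between the two $p$-divisible groups $\wt{\mathsf A}[p^\infty]$ with their extra structure. Such isomorphisms form an affine scheme over $\bZ_1\times_\bS\bZ_2$. So $Z^\natural$ is compact.

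Pull back the localized Chern character $\operatorname{ch}_n(\cO_{\bZ_1})$ along $\mathbf a$, and keep the part supported on $Z^\natural$. This gives
$$c^{\rm int}\in H^{2n}_{Z^\natural}(\cU_\bZ,\CC(n))\longrightarrow H^{2n}(\bZ^{\an},\cP(n)).$$

We claim that over $\bZ_C$, the class $c^{\rm int}$ is the pull-back of $c(\varphi_0)$, as a class with support. There, $Z^\natural$ is the locus where $g$ lifts to characteristic $0$ and moves the Tate module $h_2\wt\Lambda$ into the $K$-orbit of $h_1\wt\Lambda$. This is the part of $Z$ where $\varphi_0=1$.

Near the generic fiber of $\bZ_1$, the Gauss--Manin connection extends $f_1$ to an isomorphism of de Rham bundles. By the Kodaira--Spencer isomorphism, $\bZ_1$ is the transversal zero locus of the section that compares the two Hodge hyperplanes. So $\operatorname{ch}_n(\cO_{\bZ_1})$ is the Euler class of this section. Parallel transport agrees with the crystalline identification. Hence near $Z^\natural$, the section pulls back to $\zeta\circ g|_{\cH\oplus C}$, which is the equation of $X^+$. This proves the claim.

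\smallskip
\emph{Step 4: The generic fiber.}
Let $\Phi\in\Cc(\wt G)$. By \eqref{cd}, the class $\ev\,c(\Phi)\in H^{2n}(P,\CC(n))\otimes\Orb(\wt J)$ vanishes. Choose a trivialization $\theta$. For $g\in\wt J_{\rs}$, it differs from the tautological trivialization of $\ev_gc(\Phi)$ by a class
$$\theta_g\in H^{2n-1}(P,\CC(n))=H^{2n-1}([P/K_2],\CC(n)).$$
By the projective bundle formula, this space is one-dimensional with trivial $G$-action. Let $\lambda$ be the linear form on it given by pull-back to $\bZ_C$, followed by $\Tr_{\bZ_C}$. Modulo $\Orb(\wt J)$, the function $g\mapsto\lambda(\theta_g)$ is independent of $\theta$, and it is linear and $G$-invariant in $\Phi$.

Suppose that $\tau$ trivializes $c(\Phi)$, and take $\theta=\ev\,\tau$. Then $\theta_g$ is obtained from $\tau_g$ by integration along $M\to\Omega$. The pull-back of $M_{K_2}\to[P/K_2]$ to $\bZ_C$ is $\coprod_r\Gamma_r\backslash(M_{K_2}\times J)$. So $\lambda(\theta_g)=m\Vol(K_2)^{-1}I_\tau(g)$.

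Every $\Phi$ has a trivialization after adding a coboundary. So for $\Phi=\varphi_0$ and any choice of $\theta$,
\begin{equation}\label{lambda}
\big(g\mapsto m^{-1}\lambda(\theta_g)\big)\in\Int(\varphi).
\end{equation}
We fix such a $\theta$ on $[P/K_2]$.

\smallskip
\emph{Step 5: Degrees.}
The trace map of the flat projective scheme $\bZ_2$ gives
$$\deg:H^{2n}(\bZ^{\an},\bZ_C;\CC(n))\to H^2(\mathcal M(\cO_C),\mathcal M(C);\CC(1))\cong H^1(C,\CC(1))\cong\CC.$$
Its composition with the boundary map is $\Tr_{\bZ_C}$. On an algebraic class supported in the special fiber, it is the usual degree multiplied by $-\log|\pi_O|$, where $\pi_O$ is a uniformizer of $O$.

Let $g\in\wt J_{\rs}$. The fiber of $\cU_\bZ$ over $g$ is $\coprod_r\Gamma_r\backslash(\cZ_2^{\an}\times J)$. On the slice indexed by $h\in J$, put $g'=hgh^{-1}$. There $Z^\natural$ is the analytic space of $\cZ_2\cap(1,g')^{-1}\cZ_1$. It is compact and does not meet the generic fiber, so this intersection is a proper scheme.

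On this slice, $c^{\rm int}$ is $\operatorname{ch}_n$ of the derived pull-back of $\cO_{\cZ_1}$ under $(1,g')$. Perfect complexes with support do not change under completion along the support \cite[2.6.3]{TT}, so the image of this class on $\bZ_2$ is algebraic. The lower Chern characters vanish, because $\cZ_1$ has codimension $n$ in a regular formal scheme. By the Riemann--Roch theorem, the degree is $I(g')=I(g)$. Integrating over the quotients $\Gamma_r\backslash J$, we find that $\ev_gc^{\rm int}$, with its tautological trivialization on $\bZ_C$, has degree $mI(g)$.

By Step 3, $\theta$ trivializes $\ev\,c^{\rm int}$ on $\bZ_C$. The pair $(\ev\,c^{\rm int},\theta)$ is thus a class in
$$H^{2n}(\bZ^{\an},\bZ_C;\CC(n))\otimes\Orb(\wt J),$$
and its degree is an element of $\Orb(\wt J)$. The value of this element at $g$ is $mI(g)-\lambda(\theta_g)$. By \eqref{lambda}, we conclude that $I\in\Int(\varphi)$. The last assertion of Theorem \ref{models} now follows from Theorem \ref{main}. \qed

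\end{document}
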